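\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand\Ex{{\mathbb E}}
\newcommand\Prob{{\mathbb P}}
\newcommand\R{{\mathbb R}}
\newcommand\cE{{\mathcal E}}
\newcommand\cH{{\mathcal H}}
\newcommand\norm[1]{\|#1\|}
\newcommand\bra[1]{\langle #1\rangle}
\DeclareMathOperator\erf{erf}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Cutoff profiles for beta Dyson's Brownian motions\\ in convex potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a smooth uniformly convex potential and any $\beta>0$, we determine the cutoff time and the total variation cutoff profile of beta Dyson's Brownian motions. The time is $\lambda_1^{-1}\log N$, where $\lambda_1$ is the lowest eigenvalue of the linearized mean-field drift. The profile is an error function, and the initial configuration enters through a single amplitude. In the Gaussian case we also treat vanishing amplitude: the distance to equilibrium is an explicit function of the free cumulants of the initial configuration.
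\end{abstract}

\section{Introduction}

Beta ensembles with potential $V$ are the probability measures
\[
\pi_N(dx)=\frac1{Z_{N,\beta}}\prod_{i<j}|x_j-x_i|^\beta\prod_{i=1}^Ne^{-\beta NV(x_i)/2}\,dx
\]
on $\Omega_N=\{x\in\R^N:x_1\le\dots\le x_N\}$. Throughout, $\beta>0$ is fixed, $V\in C^\infty(\R)$ and $V''\ge\alpha>0$. Under $\pi_N$, the empirical distribution $L_x=N^{-1}\sum_i\delta_{x_i}$ converges to an equilibrium measure $\mu_V$ supported on an interval $I$, and linear statistics have Gaussian fluctuations \cite{Joh}.

The measure $\pi_N$ is invariant for beta Dyson's Brownian motions
\begin{equation}\label{SDE}
dX_i=\sigma\,dB_i+\Big(\frac2N\sum_{j\ne i}\frac1{X_i-X_j}-V'(X_i)\Big)dt,\qquad \sigma^2=\frac4{\beta N}.
\end{equation}
Let $P_t(x,\cdot)$ be the law of $X(t)$ when $X(0)=x$, and put
\[
d_N(x,t)=\norm{P_t(x,\cdot)-\pi_N}_{TV}.
\]
A cutoff is an abrupt fall of this distance from $1$ to $0$. Its profile is the limiting shape of the fall.

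We first recall earlier results. For $V(x)=x^2/2$ and $\beta\ge1$, Boursier, Chafa\"i and Labb\'e \cite{BCL} proved a cutoff for the worst initial configuration in a cube. For a fixed cube it occurs at time $\log N$ in our normalization. Their lower bound uses that the first moment is an Ornstein--Uhlenbeck process, and they asked what happens for a general $V$. Chafa\"i and Fathi \cite{CF} extended the result to diffusions whose spectral gap equals their curvature bound, and Chan-Ashing \cite{CA} treated the exactly solvable Laguerre case. Salez \cite{Salez} proved that non-negatively curved diffusions have a cutoff whenever the product of the mixing time and the spectral gap diverges. His theorem gives neither the time nor the profile. We are not aware of a result that locates the cutoff of \eqref{SDE} for a non-quadratic $V$ in our class, or that describes its dependence on a general initial configuration, even for quadratic $V$.

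This paper answers both questions. Write $\bra{\mu,f}=\int f\,d\mu$ and $g[x,y]=(g(x)-g(y))/(x-y)$. The quadratic form
\begin{equation}\label{form}
\cE(g)=\int V''g^2\,d\mu_V+\iint g[x,y]^2\,d\mu_V(x)\,d\mu_V(y)
\end{equation}
on $L^2(\mu_V)$ has eigenvalues $\lambda_1<\lambda_2\le\cdots$ and smooth orthonormal eigenfunctions $g_1>0,g_2,\dots$ (Lemma~\ref{lem:spec}). We extend each $g_k$ to a function in $C_c^\infty(\R)$ and let $\varphi_k$ be a primitive. For a compactly supported probability measure $\mu$, let $\mu_t$ be the limit of $L_{X(t)}$ when $L_{X(0)}\to\mu$ (Lemma~\ref{lem:LLN}). It does not depend on $\beta$. Finally, let $\Omega_{N,R}=\Omega_N\cap[-R,R]^N$.

\begin{theorem}\label{thm:convex}
\begin{itemize}
\item[\rm(i)] The limit
\[
A(\mu)=\lim_{t\to\infty}e^{\lambda_1t}\bra{\mu_t-\mu_V,\varphi_1}
\]
exists. The function $A$ is weakly continuous on the probability measures on each compact interval. It is strictly increasing for the stochastic order, and $A(\mu_V)=0$.
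\item[\rm(ii)] For every $R>0$ and $s\in\R$, as $N\to\infty$,
\[
\sup_{x\in\Omega_{N,R}}\left|d_N\Big(x,\frac{\log N}{\lambda_1}+s\Big)-\erf\Big(\frac{\sqrt{\beta\lambda_1}}4\,|A(L_x)|\,e^{-\lambda_1s}\Big)\right|\to0 .
\]
\end{itemize}
\end{theorem}

By (i), at most one translate of a given measure has zero amplitude. Note that $\lambda_1>\min_IV''$ unless $V''$ is constant on $I$, so the curvature bound does not give the cutoff time.

\begin{corollary}\label{cor:worst}
Let $A_R=\max(|A(\delta_R)|,|A(\delta_{-R})|)$. Then $A_R>0$ and
\[
\sup_{x\in\Omega_{N,R}}d_N\Big(x,\frac{\log N}{\lambda_1}+s\Big)\to\erf\Big(\frac{\sqrt{\beta\lambda_1}}4A_Re^{-\lambda_1s}\Big).
\]
If $1/|V'|$ is integrable at $\pm\infty$, as for a quartic potential, then $A_\infty=\lim_RA_R$ is finite and the same holds for the supremum over all of $\Omega_N$.
\end{corollary}

In the Gaussian case we can also describe configurations of zero amplitude. Let $\kappa_k(\mu)$ be the free cumulants of $\mu$, and let $\bar\kappa_k(\mu)=\kappa_k(\mu)-\delta_{k2}$.

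\begin{theorem}\label{thm:Gauss}
Let $V(x)=x^2/2$ and
\[
\Sigma_N(x,t)=N^2\sum_{k\ge1}\frac{\bar\kappa_k(L_x)^2}{k}\,e^{-2kt}.
\]
For every $R>0$ and $\theta>0$, as $N\to\infty$,
\[
\sup_{x\in\Omega_{N,R}}\ \sup_{t\ge\theta\log N}\Big|d_N(x,t)-\erf\Big(\tfrac14\sqrt{\beta\,\Sigma_N(x,t)}\Big)\Big|\to0 .
\]
\end{theorem}

For example, let $x$ consist of the quantiles of a compactly supported measure whose first non-semicircular moment is the $k$th. Then the cutoff occurs at time $k^{-1}\log N$.

The main idea comes from Nakano, Trinh and Trinh \cite{NTT}, who built on Cabanal-Duvillard \cite{CD}. They test the empirical measure process against primitives of orthogonal polynomials. This diagonalizes the linearized drift and yields central limit theorems for moment processes. We apply the same choice of test functions to the \emph{difference} of two solutions driven by the same noise, over times of order $\log N$. We then show that finitely many of these moment processes determine the whole difference, at the precision $o(1/N)$ that total variation requires.

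Several other ingredients are borrowed. Eigenfunctions for a general $V$ were used for normal approximation by Lambert, Ledoux and Webb \cite{LLW}. The coupling and its parabolic equation are those of Bourgade, Erd\H{o}s, Yau and Yin \cite{BEYY}. The comparison of systems of different sizes follows Guillin, Le Bris and Monmarch\'e \cite{GLM}. The change of variables in Lemma~\ref{lem:CLT} is a finite form of Johansson's argument \cite{Joh}. Profiles of a similar shape occur for small noise in a fixed dimension \cite{BJ}.

Section 2 proves Theorem~\ref{thm:convex} and its corollary. Section 3 proves Theorem~\ref{thm:Gauss}.

\section{Convex case}

We use the following known facts. Equation \eqref{SDE} has a unique strong solution from every $x\in\Omega_N$, and each $|X_i-X_j|^{-1}$ is almost surely locally integrable in time \cite{CL}. (This is stated there for Lipschitz $V'$ and extends by localization, since convexity prevents explosion.) The drift is minus the gradient of a convex function, and the solution is the limit in law of the diffusions given by the Moreau--Yosida regularizations of that function \cite{Cepa}. Hence $\pi_N$ is invariant. The reverse Poincar\'e inequality \cite[\S4.7]{BGL} passes to the limit and gives
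\begin{equation}\label{smoothing}
\norm{P_h(x,\cdot)-P_h(y,\cdot)}_{TV}\le\frac{|x-y|}{2\sigma\sqrt h}.
\end{equation}

The density of $\mu_V$ on $I=[a_-,a_+]$ is $\rho(x)=S(x)\sqrt{(x-a_-)(a_+-x)}$, where
\[
S(x)=\frac1{2\pi^2}\int_I\frac{V'[x,y]\,dy}{\sqrt{(y-a_-)(a_+-y)}}
\]
is smooth and positive. Moreover (see \cite[Chapter IV]{ST}),
\begin{equation}\label{EL}
V'(x)=2\,\mathrm{p.v.}\!\int\frac{d\mu_V(y)}{x-y},\qquad x\in I .
\end{equation}
The truncated integrals in \eqref{EL} are uniformly bounded, because $\rho$ is H\"older continuous.

Let $\gamma\colon(0,1)\to I$ be the quantile function of $\mu_V$. It is H\"older of order $2/3$. We identify a vector $x\in\R^N$ with the step function $s\mapsto x_{\lceil Ns\rceil}$, and $g\in L^2(\mu_V)$ with $g\circ\gamma$. The norms $\norm\cdot_p$ are those of $L^p(0,1)$. The norm and inner product of $L^2(0,1)$ are written $\norm\cdot$ and $(\cdot,\cdot)$. Constants may depend on $V$, $\beta$, $R$ and the test functions, but not on $N$, $x$ or $t$.

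For smooth $f$ with $g=f'$, It\^o's formula reads
\begin{equation}\label{Ito}
d\bra{L_X,f}=\frac\sigma N\sum_ig(X_i)\,dB_i+F_g(L_X)\,dt+\frac1N\Big(\frac2\beta-1\Big)\bra{L_X,g'}\,dt,
\end{equation}
where $F_g(\mu)=\iint g[x,y]\,d\mu\,d\mu-\bra{\mu,V'g}$. Define
\begin{equation}\label{H}
\cH g(x)=\frac d{dx}\Big(V'(x)g(x)-2\int g[x,y]\,d\mu_V(y)\Big).
\end{equation}
Suppose that $\norm{x-\gamma}_\infty$ and $\norm{x'-\gamma}_\infty$ are at most $\eta\le C$, and let $u=x-x'$. Differentiate along the segment from $x'$ to $x$, and replace the points of the segment by $\gamma$. This gives
\begin{equation}\label{lin}
\begin{aligned}
\bra{L_x-L_{x'},f}&=(u,g)+O(\eta\norm u_1),\\
F_g(L_x)-F_g(L_{x'})&=-(u,\cH g)+O(\eta\norm u_1).
\end{aligned}
\end{equation}

\subsection{Law of large numbers}

Let $Y$ be the stationary solution of \eqref{SDE}, and set
\[
\tau=\inf\{t\ge0:\norm{Y(t)-\gamma}_\infty>2N^{-1/4}\}.
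\]

\begin{lemma}\label{lem:LLN}
\begin{itemize}
\item[\rm(i)] $\Prob(\tau\le N)\to0$.
\item[\rm(ii)] Let $\mu$ be compactly supported, with quantile function $\xi_0$. There are deterministic measures $\mu_t$, independent of $\beta$, whose quantile functions $\xi_t$ satisfy, for all $x\in\Omega_N$,
\[
\Ex\norm{X(t)-\xi_t}^2\le e^{-2\alpha t}\norm{x-\xi_0}^2+C/N .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $X'$ be an independent solution with $N'$ particles and possibly another $\beta$. We also allow $X'\equiv\gamma$, with $N'=\infty$. Put $v=X-X'$ and let $p\ge2$ be even. In It\^o's formula for $\norm v_p^p$, the interaction terms symmetrize to
\[
p\iint\big(v(s)^{p-1}-v(s')^{p-1}\big)\Big(\frac1D-\frac1{D'}\Big)ds\,ds' .
\]
Here $D=X(s)-X(s')$, $D'=X'(s)-X'(s')$, and $1/0$ is read as $0$. When $X'\equiv\gamma$, this is obtained by subtracting \eqref{EL}, integrated against $v^{p-1}$.

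We have $v(s)-v(s')=D-D'$ and $DD'\ge0$. So the integrand is non-positive if $DD'\ne0$. If exactly one of $D,D'$ vanishes, the integrand is a difference quotient of $v^{p-1}$, and is at most $(p-1)(v(s)^{p-2}+v(s')^{p-2})$. For fixed $s$, this happens on a set of measure at most $1/N+1/N'$. Adding the confinement and the second order terms, we get
\begin{equation}\label{pnorm}
d\norm v_p^p\le\Big(-\alpha p\norm v_p^p+C_p\Big(\frac1N+\frac1{N'}\Big)\int_0^1v^{p-2}\Big)dt+dM
\end{equation}
for a local martingale $M$.

Take $X=Y$ and $X'\equiv\gamma$. Then $d[M]\le C_pN^{-2}\norm v_{2p-2}^{2p-2}\,dt$, and all moments are finite. Stationarity and induction on $p$ give $\Ex\norm v_p^p\le C_pN^{-p/2}$. By \eqref{pnorm} and Doob's inequality,
\[
\Ex\sup_{t\le N}\norm v_{12}^{12}\le CN^{-5}.
\]
Thus $\sup_{t\le N}\norm v_{12}\le N^{-1/3}$ with probability $1-O(1/N)$. Since $\norm v_\infty\le N^{1/12}\norm v_{12}+CN^{-2/3}$, (i) follows.

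For $p=2$, \eqref{pnorm} gives
\[
\Ex\norm{X(t)-X'(t)}^2\le e^{-2\alpha t}\norm{x-x'}^2+C(1/N+1/N').
\]
Apply this to independent systems whose initial data tend to $\xi_0$. Their means form a Cauchy sequence and their variances tend to zero, so they have a deterministic limit $\xi_t$. Letting $N'\to\infty$ proves (ii).
\end{proof}

From now on, \emph{all solutions with $N$ particles are driven by the same Brownian motions as $Y$}. The difference $u=X-X'$ of two solutions is absolutely continuous, and
\begin{equation}\label{par}
\dot u_i=-c_iu_i-\frac2N\sum_{j\ne i}\frac{u_i-u_j}{(X_i-X_j)(X_i'-X_j')},\qquad c_i=V'[X_i,X_i']\ge\alpha .
\end{equation}
The denominators are positive for almost every $t$. By the maximum principle, $u(0)\ge0$ implies $u(t)\ge0$, and $\norm{u(t)}_\infty\le e^{-\alpha t}\norm{u(0)}_\infty$. Taking $X'=Y$, we see that every solution started in $\Omega_{N,R}$ satisfies
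\begin{equation}\label{eta}
\norm{X(t)-\gamma}_\infty\le\eta(t):=C(e^{-\alpha t}+N^{-1/4}),\qquad t<\tau .
\end{equation}
The same comparison shows that $\mu_t=\mu_V$ when $\mu=\mu_V$.

\subsection{Moment processes of eigenfunctions}

\begin{lemma}\label{lem:spec}
There is an orthonormal basis $\{g_k\}$ of $L^2(\mu_V)$ with $g_k\in C^\infty(I)$ and $\cH g_k=\lambda_kg_k$ on $I$. Here $0<\lambda_1<\lambda_2\le\cdots\to\infty$ and $\min_Ig_1>0$. For smooth $g$ we have $\cE(g)=(g,\cH g)$, and
\begin{equation}\label{Bessel}
\cE(v)\ge\sum_k\lambda_k(v,g_k)^2\qquad\text{for all }v\in L^2(\mu_V).
\end{equation}
\end{lemma}

\begin{proof}
Parametrize $I$ by $x=a+r\cos\vartheta$, $\vartheta\in[0,\pi]$, and write $g\rho=w=\sum_nw_n\sin n\vartheta$. The map $g\mapsto w$ is unitary from $L^2(\mu_V)$ onto $L^2(d\vartheta/S)$. By \eqref{EL} and the classical formula for the Hilbert transform of $\sin n\vartheta$, the bracket in \eqref{H} equals
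\[
2\,\mathrm{p.v.}\!\int\frac{g(y)\rho(y)}{x-y}\,dy=2\pi\sum_nw_n\cos n\vartheta .
\]
Hence $\cH$ corresponds to $w\mapsto2\pi S\,|\partial_\vartheta|w$ on odd periodic functions, where $|\partial_\vartheta|\sin n\vartheta=n\sin n\vartheta$. This operator is positive and self-adjoint, with compact resolvent. Its eigenfunctions lie in every Sobolev space by bootstrapping, so their coefficients $w_n$ decay rapidly. Therefore $g=(rS)^{-1}\sum_nw_nU_{n-1}(\cos\vartheta)$ is smooth on $I$, where $U_n$ are the Chebyshev polynomials of the second kind.

By \eqref{EL} again, for smooth $g$ and $x\in I$,
\begin{equation}\label{Hpv}
\cH g(x)=V''(x)g(x)+2\,\mathrm{p.v.}\!\int\frac{g(x)-g(y)}{(x-y)^2}\,d\mu_V(y),
\end{equation}
and the truncated integrals are uniformly bounded. Symmetrizing them gives $\cE(v,g)=(v,\cH g)$ whenever $\cE(v)<\infty$. Bessel's inequality for the inner product $\cE$ now gives \eqref{Bessel}.

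If $g$ changes sign, then $\cE(|g|)<\cE(g)$. By \eqref{Bessel}, an eigenfunction for $\lambda_1$ therefore has constant sign, say $g\ge0$. At a zero of $g$ in $I$, \eqref{Hpv} would give $\cH g<0=\lambda_1g$. So $g>0$ on $I$. Two such functions cannot be orthogonal, and $\lambda_1$ is simple.
\end{proof}

In the next two lemmas, each of $X$ and $X'$ is either $Y$ or a solution started in $\Omega_{N,R}$. We put $u=X-X'$ and $m_k=\bra{L_X-L_{X'},\varphi_k}$.

\begin{lemma}\label{lem:mode}
For $t<\tau$, we have $m_k=(u,g_k)+O(\eta\norm u_1)$ and
\[
dm_k=-\lambda_km_k\,dt+O(\eta\norm u_1)\,dt+dM_k,
\]
where $M_k$ is a martingale with $d[M_k]\le CN^{-2}\norm u^2dt$.
\end{lemma}

\begin{proof}
Subtract the formulas \eqref{Ito} for $X$ and $X'$, and use \eqref{lin}, \eqref{eta} and $\cH g_k=\lambda_kg_k$. The martingale part is $\frac\sigma N\sum_i(g_k(X_i)-g_k(X_i'))\,dB_i$, and $\sigma^2/N=4/(\beta N^2)$.
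\end{proof}

The following estimate allows us to recover $u$ from finitely many moment processes.

\begin{lemma}\label{lem:fast}
Fix $K\ge1$ and $\varepsilon>0$. For $k\le K$, let $\hat m_k$ be any processes with $\hat m_k=(u,g_k)+O(\eta\norm u)$ for $t<\tau$. There is a constant $t_0$ such that, for large $N$ and almost every $t\in[t_0,\tau)$,
\[
\frac d{dt}\norm u^2\le-2(\lambda_{K+1}-\varepsilon)\norm u^2+2\sum_{k\le K}(\lambda_{K+1}-\lambda_k)\,\hat m_k^2 .
\]
\end{lemma}

\begin{proof}
Let $\cE_\delta$ be the form \eqref{form} with $g[x,y]^2$ replaced by $(g(x)-g(y))^2/(|x-y|+\delta)^2$. By \eqref{par},
\[
-\frac12\frac d{dt}\norm u^2=\frac1N\sum_ic_iu_i^2+\frac1{N^2}\sum_{i\ne j}\frac{(u_i-u_j)^2}{(X_i-X_j)(X_i'-X_j')} .
\]
By \eqref{eta}, this is at least $\cE_\delta(u)-C\eta\norm u^2$ as soon as $2\eta\le\delta$. Also $\hat m_k^2=(u,g_k)^2+O(\eta\norm u^2)$. It therefore suffices to find $\delta>0$ such that, for every unit vector $v\in L^2(\mu_V)$,
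\begin{equation}\label{coercive}
\cE_\delta(v)\ge\lambda_{K+1}-\frac\varepsilon2-\sum_{k\le K}(\lambda_{K+1}-\lambda_k)(v,g_k)^2 .
\end{equation}

Suppose that \eqref{coercive} fails for unit vectors $v_n$ and $\delta_n\to0$. Then $\cE_{\delta_n}(v_n)\le\lambda_{K+1}$. Divide $I$ into intervals $J$ of equal length $\ell$. Each has $\mu_V(J)\ge c\ell^{3/2}$. Let $\bar v_n$ be the step function formed by the $\mu_V$-averages of $v_n$ over these intervals. If $\delta_n\le\ell$, then
\[
\norm{v_n-\bar v_n}^2=\sum_J\frac1{2\mu_V(J)}\iint_{J\times J}(v_n(x)-v_n(y))^2\,d\mu_V\,d\mu_V\le C\ell^{1/2}\,\cE_{\delta_n}(v_n).
\]
Since $\ell$ can be arbitrarily small, a subsequence of $v_n$ converges in $L^2$ to a unit vector $v$. Each $\cE_\delta$ is continuous on $L^2$, and $\cE_\delta\uparrow\cE$ as $\delta\downarrow0$. Hence $\cE(v)$ is at most the right side of \eqref{coercive}. This contradicts \eqref{Bessel}.
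\end{proof}

\subsection{Central limit theorem and total variation}

Fix $\psi\in C_c^\infty(\R)$. Let $Q=\frac\beta4\cE(\psi)$, and define
\[
W_N(y)=\frac{\beta N}2F_\psi(L_y)+\Big(1-\frac\beta2\Big)\bra{L_y,\psi'},\qquad T_z(y)_i=y_i+\frac zN\psi(y_i).
\]
For fixed real $z$ and large $N$, $T_z$ is a bijection of $\Omega_N$.

\begin{lemma}\label{lem:CLT}
Under $\pi_N$, $W_N$ converges in distribution to $\mathcal N(0,2Q)$. Moreover,
\[
\norm{(T_1)_*\pi_N-\pi_N}_{TV}\to\erf(\sqrt Q/2).
\]
\end{lemma}

\begin{proof}
The density of $(T_z^{-1})_*\pi_N$ with respect to $\pi_N$ is $e^{\Lambda_z}$, where
\begin{align*}
\Lambda_z(y)={}&\frac\beta2\sum_{i\ne j}\log\Big(1+\frac zN\psi[y_i,y_j]\Big)+\sum_i\log\Big(1+\frac zN\psi'(y_i)\Big)\\
&-\frac{\beta N}2\sum_i\big(V(T_z(y)_i)-V(y_i)\big).
\end{align*}
Taylor's formula gives $\Lambda_z=zW_N-z^2Q_N+O(1/N)$, uniformly in $y$. Here $Q_N$ is defined like $Q$, with $L_y$ in place of $\mu_V$. It is bounded, and converges to $Q$ in probability.

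Since $\Ex e^{\Lambda_z}=1$ for every $z$, each sequence $e^{zW_N}$ is bounded in $L^2$. It follows that $\Ex e^{zW_N}\to e^{z^2Q}$, which is the first claim. The distance in the second claim equals $\Ex(1-e^{\Lambda_1})_+$. It converges to $\Ex(1-e^{W-Q})_+=\erf(\sqrt Q/2)$, where $W\sim\mathcal N(0,2Q)$.
\end{proof}

\begin{lemma}\label{lem:TV}
Let $X(0)=x^N\in\Omega_{N,R}$ and $u=X-Y$. Suppose that $t_N\to\infty$, $t_N\le N$, and $\norm{Nu(t_N)-\psi}\to0$ in probability. Then, for every $h>0$,
\[
\limsup_Nd_N(x^N,t_N+h)\le\erf\Big(\tfrac14\sqrt{\beta\cE(\psi)}\Big)\le\liminf_Nd_N(x^N,t_N).
\]
\end{lemma}

\begin{proof}
The middle term is $\erf(\sqrt Q/2)$. Write $X,Y$ for the values at time $t_N$. The hypothesis and Lemma~\ref{lem:LLN}(i) give $N\norm{X-T_1Y}\to0$ in probability. Since $P_h$ contracts total variation and preserves $\pi_N$, \eqref{smoothing} gives
\[
d_N(x^N,t_N+h)\le\Ex\min\Big(1,\frac{CN\norm{X-T_1Y}}{\sqrt h}\Big)+\norm{(T_1)_*\pi_N-\pi_N}_{TV}.
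\]
The upper bound follows from Lemma~\ref{lem:CLT}.

For the lower bound we may assume $Q>0$. By \eqref{lin} and \eqref{eta},
\[
W_N(X)-W_N(Y)\to-\frac\beta2(\psi,\cH\psi)=-2Q
\]
in probability. Thus $W_N(X)$ and $W_N(Y)$ are asymptotically $\mathcal N(-2Q,2Q)$ and $\mathcal N(0,2Q)$. The probabilities that they give to $(-\infty,-Q)$ differ in the limit by $\erf(\sqrt Q/2)$.
\end{proof}

\subsection{Cutoff profile}

\begin{proof}[Proof of Theorem~\rm\ref{thm:convex}]
Let $x^N\in\Omega_{N,R}$ with $L_{x^N}\to\mu$, and let $u=X-Y$. Put
\[
U(t)=e^{\lambda_1t}\norm{u(t)},\qquad n(t)=e^{\lambda_1t}m_1(t),\qquad \Delta=\lambda_2-\lambda_1,\qquad T=\frac{2\log N}{\lambda_1}.
\]
Suprema over time are restricted to $t\le T$ and $t<\tau$, and an empty supremum is zero.

Step 1: a bound on $U$. Apply Lemma~\ref{lem:fast} with $K=1$ and $\varepsilon\le\Delta/2$. For $t\ge t_1\ge t_0(\varepsilon)$, it gives
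\begin{equation}\label{U}
U(t)^2\le e^{-2(\Delta-\varepsilon)(t-t_1)}U(t_1)^2+\frac\Delta{\Delta-\varepsilon}\sup_{[t_1,t]}n^2 .
\end{equation}
Let $t_*\ge t_0(\Delta/2)$ and $U^*=\sup_{t\ge t_*}U(t)$, which is bounded for each $N$. By Lemma~\ref{lem:mode} and Doob's inequality, for $t_1\ge t_*$,
\begin{equation}\label{n}
\Big\|\sup_{t\ge t_1}|n(t)-n(t_1)|\Big\|_{L^2(\Prob)}\le C\big(e^{-\alpha t_1}+N^{-1/4}\log N\big)\norm{U^*}_{L^2(\Prob)} .
\end{equation}
The constant $C$ does not depend on $t_*$. On the other hand, \eqref{U} gives
\[
U^*\le C(t_*)+\sqrt2\sup_{t\ge t_*}|n(t)-n(t_*)| .
\]
Fix $t_*$ so large that the last term can be absorbed by means of \eqref{n}. Then $\norm{U^*}_{L^2(\Prob)}\le C$ for large $N$.

Step 2: the amplitude. For fixed $t$, Lemma~\ref{lem:LLN} shows that $n(t)$ converges in probability to $a(t)=e^{\lambda_1t}\bra{\mu_t-\mu_V,\varphi_1}$. By \eqref{n},
\[
|a(t_2)-a(t_1)|\le Ce^{-\alpha t_1},\qquad t_2\ge t_1\ge t_* .
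\]
Hence $a(t)\to A(\mu)$, uniformly over measures on $[-R,R]$. Each $a(t)$ is continuous in $\mu$ by Lemma~\ref{lem:LLN}(ii), so $A$ is continuous. Clearly $A(\mu_V)=0$.

Step 3: the profile. Let $t_N=\lambda_1^{-1}\log N+s$ and $A=A(\mu)$. By \eqref{n} and Step 2,
\[
\lim_{t_1\to\infty}\limsup_N\Prob\Big(\sup_{t\ge t_1}|n(t)-A|>\varepsilon\Big)=0
\]
for every $\varepsilon>0$. With Lemma~\ref{lem:mode}, this gives $e^{\lambda_1t_N}(u(t_N),g_1)\to A$ in probability. In \eqref{U} with $t=t_N$, let $N\to\infty$, then $t_1\to\infty$, then $\varepsilon\to0$. We obtain $(U(t_N)^2-A^2)_+\to0$ in probability. Expanding the square now gives $\norm{e^{\lambda_1t_N}u(t_N)-Ag_1}\to0$, that is,
\[
\norm{Nu(t_N)-Ae^{-\lambda_1s}g_1}\to0\quad\text{in probability.}
\]
Apply Lemma~\ref{lem:TV} at $s$ and at $s-h$, use $\cE(g_1)=\lambda_1$, and let $h\to0$. This proves the convergence in (ii) along $x^N$. The argument applies along any subsequence, so compactness and the continuity of $A$ give the uniform statement.

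Step 4: monotonicity. Let $\mu\ne\mu'$ have quantile functions $\xi_0\ge\xi_0'$. Start $X$ and $X'$ from the corresponding quantiles, so that $u=X-X'\ge0$. Summing \eqref{par} over $i$ gives $\frac d{dt}\norm u_1\ge-C\norm u_1$ for $t<\tau$. In the limit, $\xi_t\ge\xi_t'$ and $\norm{\xi_t-\xi_t'}_1>0$ for all $t$.

Let $\bar m(t)=\bra{\mu_t-\mu_t',\varphi_1}$. Passing to the limit in the integrated form of Lemma~\ref{lem:mode}, we find that $\bar m$ is absolutely continuous, with
\[
|\bar m'+\lambda_1\bar m|\le Ce^{-\alpha t}\norm{\xi_t-\xi_t'}_1,\qquad \bar m\ge\Big(\min_Ig_1-Ce^{-\alpha t}\Big)\norm{\xi_t-\xi_t'}_1 .
\]
For large $t$ it follows that $\bar m>0$ and $|(\log\bar m)'+\lambda_1|\le Ce^{-\alpha t}$. Therefore $A(\mu)-A(\mu')=\lim_te^{\lambda_1t}\bar m(t)>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\rm\ref{cor:worst}]
For finite $R$, the claim follows from the theorem, because $A(\delta_{-R})\le A(L_x)\le A(\delta_R)$ and $A(\delta_{-R})<A(\delta_R)$.

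Now assume the integrability condition and let $x\in\Omega_N$ be arbitrary. Before time $\tau$, all $|Y_i|$ are bounded by a constant $R_0$. By \eqref{par}, $\bar u=\max_i(X_i-Y_i)$ satisfies
\[
\bar u'\le-V'(\bar u-R_0)+V'(R_0),
\]
and the minimum satisfies a symmetric inequality. So for each $h>0$ there is $R(h)$, independent of $x$ and $N$, such that $X(h)\in\Omega_{N,R(h)}$ on $\{\tau>h\}$. By the Markov property,
\[
\sup_{x\in\Omega_{N,R}}d_N(x,t+h)\le\sup_{x\in\Omega_N}d_N(x,t+h)\le\sup_{x\in\Omega_{N,R(h)}}d_N(x,t)+o(1).
\]
Comparing the outer terms gives $A_R\le e^{\lambda_1h}A_{R(h)}$ for every $R$, so $A_\infty<\infty$. Letting $R\to\infty$ on the left and $h\to0$ on the right completes the proof.
\end{proof}

\section{Gaussian case}

Let $V(x)=x^2/2$. Then $\mu_V$ is the semicircle law on $[-2,2]$ and $2\pi S=1$. The proof of Lemma~\ref{lem:spec} gives $\lambda_k=k$ and $g_k(x)=U_{k-1}(x/2)$ on $I$. The error term in Lemma~\ref{lem:mode} is too large to follow a high mode from time zero. We remove its main part by passing to free cumulants, which are nonlinear corrections of the same moment processes.

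If $\mu$ has moments $s_j$, let $G(z)=\sum_{j\ge0}s_jz^{-j-1}$. The formal inverse of $G$ is
\[
\mathcal K(w)=w^{-1}+\sum_{k\ge1}\kappa_k(\mu)w^{k-1}.
\]
Each $\kappa_k$ is a polynomial in $s_1,\dots,s_k$, and $|\kappa_k(\mu)|\le C^k$ for $\mu$ supported in $[-R,R]$ \cite{NS}.

\begin{lemma}\label{lem:cum}
Let $X(0)=x\in\Omega_{N,R}$, $u=X-Y$ and $D_k=\kappa_k(L_X)-\kappa_k(L_Y)$. For $t<\tau$,
\begin{align}
D_k(t)&=k\,(u,g_k)+O(\eta\norm u),\label{D1}\\
D_k(t)&=e^{-kt}\big(\bar\kappa_k(L_x)-\zeta_k\big)+r_k(t).\label{D2}
\end{align}
Here $N\zeta_k$ is tight and $\Ex[r_k(t)^2;\,t<\tau]\le CN^{-2}e^{-t}$.
\end{lemma}

\begin{proof}
At the semicircle law, $\mathcal K(w)=w+1/w$. A variation $\delta\mu$ of zero mass changes $\mathcal K$ by
\[
-\mathcal K'(w)\,\delta G(\mathcal K(w))=-\partial_w\int\log(1-xw+w^2)\,\delta\mu(dx)=\sum_{k\ge1}\bra{\delta\mu,2T_k(x/2)}\,w^{k-1},
\]
where $T_k$ now denotes the Chebyshev polynomial of the first kind. The derivative of $2T_k(x/2)$ is $kU_{k-1}(x/2)$. The moments of $L_X$ and $L_Y$ are within $O(\eta)$ of the semicircular ones, and within $O(\norm u)$ of each other. So \eqref{D1} follows from \eqref{lin}.

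The term $F_g$ in \eqref{Ito} acts on moments as the vector field
\[
\dot s_j=j\sum_{a+b=j-2}s_as_b-js_j,\qquad\text{that is,}\qquad\dot G=-(G^2)'+(zG)' .
\]
For the inverse series this reads $\dot{\mathcal K}=2w-\mathcal K-w\mathcal K'$, that is, $\dot\kappa_k=-k\bar\kappa_k$. It\^o's formula therefore gives
\begin{equation}\label{Itok}
d\bar\kappa_k(L_X)=-k\bar\kappa_k(L_X)\,dt+\frac1Np_k(L_X)\,dt+\frac\sigma N\sum_iq_k(X_i,L_X)\,dB_i .
\end{equation}
Here $p_k$ is a polynomial in the moments, and $q_k$ is a polynomial in $X_i$ and the moments. Their degrees and coefficients are bounded in $N$.

Set $\zeta_k=\bar\kappa_k(L_{Y(0)})$. Integrating \eqref{Itok} for $Y$ up to time $\log N$ shows that $N\bar\kappa_k(L_{Y(\log N)})$ is tight. By stationarity, so is $N\zeta_k$.

Finally, subtract the equations \eqref{Itok} for $X$ and $Y$. Before time $\tau$,
\[
dD_k=-kD_k\,dt+O(N^{-1}\norm u)\,dt+dM,\qquad d[M]\le CN^{-2}\norm u^2dt,
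\]
and $\norm{u(t)}\le Ce^{-t}$. Variation of constants gives \eqref{D2}, with $\Ex[r_k(t)^2;t<\tau]\le CN^{-2}(1+t)^2e^{-2t}$.
\end{proof}

\begin{proof}[Proof of Theorem~\rm\ref{thm:Gauss}]
Let $x^N\in\Omega_{N,R}$ and $t_N\ge\theta\log N$. It suffices to prove the claim along a further subsequence of any subsequence. Both $d_N$ and $\Sigma_N$ are non-increasing in $t$, and $\Sigma_N(x^N,2\log N)\to0$. So we may assume $t_N\le2\log N$. Fix $K>2/\theta$. The terms with $k>K$ contribute $o(1)$ to $\Sigma_N(x^N,t_N)$.

Suppose first that $\Sigma_N(x^N,t_N)$ is bounded. Along a subsequence,
\[
\frac Nk\,\bar\kappa_k(L_{x^N})\,e^{-kt_N}\to a_k\quad(k\le K),\qquad\Sigma_N(x^N,t_N)\to\sum_{k\le K}ka_k^2=\cE(\psi),
\]
where $\psi=\sum_{k\le K}a_kg_k$. Let $\varepsilon\in(0,1)$ and $\Lambda=K+1-\varepsilon$. By \eqref{D1}, Lemma~\ref{lem:fast} applies with $\hat m_k=D_k/k$. On $\{\tau>t_N\}$ it gives
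\[
N^2\norm{u(t_N)}^2\le CN^2e^{-2\Lambda(t_N-t_0)}+2\sum_{k\le K}(K+1-k)\int_{t_0}^{t_N}e^{-2\Lambda(t_N-t)}\frac{N^2D_k(t)^2}{k^2}\,dt .
\]
The first term tends to zero, since $\Lambda\theta>1$. Insert \eqref{D2} in the integrals. The weighted integrals of $N^2e^{-2kt}\zeta_k^2$ and of $N^2r_k(t)^2$ are $e^{-t_N}$ times tight random variables. Hence, up to a term tending to zero in probability,
\[
N^2\norm{u(t_N)}^2\le\sum_{k\le K}\frac{K+1-k}{K+1-k-\varepsilon}\,a_k^2 .
\]
As $\varepsilon$ is arbitrary, $(N^2\norm{u(t_N)}^2-\norm\psi^2)_+\to0$ in probability. By \eqref{D1} and \eqref{D2}, we also have $N(u(t_N),g_k)\to a_k$ for $k\le K$. Expanding the square gives $\norm{Nu(t_N)-\psi}\to0$ in probability.

The same argument works at time $t_N-h$, with $a_ke^{kh}$ in place of $a_k$. Apply Lemma~\ref{lem:TV} at both times and let $h\to0$. We conclude that $d_N(x^N,t_N)\to\erf(\frac14\sqrt{\beta\cE(\psi)})$, as required.

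It remains to treat the case $\Sigma_N(x^N,t_N)\to\infty$. For any $b>0$ and large $N$, choose $t_N'\in[t_N,2\log N]$ with $\Sigma_N(x^N,t_N')=b$. By the first case,
\[
d_N(x^N,t_N)\ge d_N(x^N,t_N')\to\erf\big(\tfrac14\sqrt{\beta b}\big).
\]
Letting $b\to\infty$ gives $d_N(x^N,t_N)\to1$.
\end{proof}

\begin{remark}
Two cases are not covered. For a non-quadratic $V$ and $A(L_x)\to0$, Theorem~\ref{thm:convex} shows that mixing is complete before the window around $\lambda_1^{-1}\log N$, but it does not give the earlier time. The high temperature regime $\beta N\to2c$ of \cite{NTT} also needs a different argument. There the equilibrium measure has unbounded support and the noise contributes to the linearized drift, so the pathwise estimate of Lemma~\ref{lem:fast} is not available.
\end{remark}

\end{document}
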